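\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[all, cmtip]{xy}
\usepackage[colorlinks=true, linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\newcommand{\teq}{\addtocounter{subsubsection}{1}\tag{\thesubsubsection}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MU}{\mathrm{MU}}
\DeclareMathOperator{\Lci}{Lci}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
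\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Multiplicities and Hilbert schemes of complete intersections]{Multiplicities in generic families and homology of Hilbert schemes of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest multiplicity of a solution of $n$ equations in $n$ unknowns occurring in codimension $a$ is asymptotic to $(n-1)!\,a$. As an application, we prove homological stability for Hilbert schemes of local complete intersection points on open $n$-folds, with the optimal slope $2/(n-1)!$ when $n\geq 4$. For affine space, the stable homology is that of a component of $\Omega^{2n}\MU(n)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Suppose that $n$ equations in $n$ unknowns have a solution at the origin. How many conditions on their coefficients are needed for it to have multiplicity at least $k$? For $n=1$ the answer is $k-1$. It is again $k-1$ for $n=2$, by the work of Brian\c{c}on~\cite{Bri} and Iarrobino~\cite{Iar77} on the punctual Hilbert scheme of the plane. For $n\geq 3$ this pattern breaks down, as is shown by parameter counts going back to Iarrobino~\cite{Iar83} and Granger~\cite{Gra}. The general problem was posed by Pukhlikov~\cite{Puk} in connection with birational rigidity. He treated codimensions $a\leq n$, where he bounded the multiplicity by a quantity exponential in $\sqrt n$.

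The same numbers control a question in topology. The homology of the configuration spaces of an open manifold stabilizes with slope $1/2$, by McDuff~\cite{McD} and Segal~\cite{Seg}. On a smooth variety, the configuration space has a smooth partial compactification, the Hilbert scheme of finite local complete intersections. In the case of $\mathbb{A}^\infty$ these schemes model the infinite loop space of algebraic cobordism~\cite{EHKSY, BEHKSY}. Their behavior changes in finite dimension: it is observed in~\cite[Sect.~1]{BEHKSY} that the motive in length $3$ is pure Tate for $\mathbb{A}^\infty$, by~\cite{HJNTY}, but not for $\mathbb{A}^n$ with $2\leq n<\infty$.

In this paper we fix $n$ and let the codimension, or the number of points, grow. We solve Pukhlikov's problem asymptotically, with the exact constant, and deduce the optimal slope of homological stability in every dimension $n\geq4$.

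\subsection{Multiplicity and codimension} We first explain informally where the constant $(n-1)!$ comes from.

\subsubsection{Systems of high order} If all $n$ equations vanish to order $e$, the multiplicity is at least $e^n$. This costs about $e^n/n!$ conditions for each equation, so about $e^n/(n-1)!$ in total. The difficulty is to prove that no other family does better. The conditions for high multiplicity are not linear, and no classification of the resulting loci is known.

\subsubsection{Interleaved grids} Put $m=n-1$, and eliminate $m$ of the variables. The multiplicity is then at most the order of vanishing of a resultant in the last variable. We will degenerate this resultant to a monomial in which every exponent is at most $m!$. After the degeneration, each condition on the coefficients raises the order of vanishing by at most $m!$.

To find the monomial, we degenerate the $m+1$ hypersurfaces so that their tropicalizations are slightly shifted copies of the cubical grid in $\RR^m$. The coefficients of one equation correspond to the cubes of its grid. The exponent of a coefficient is the number of points of its cube at which the other $m$ grids meet, and there are at most $m!$ such points.

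\subsection{Summary of main results} \label{subsec:summary} Let $n\geq 2$, let $\OO$ be the ring of complex formal power series in $n$ variables, and let $\mm$ be its maximal ideal. For $f\in\mm^{\oplus n}$, put
\[
	\mu(f)=\dim_\CC \OO/(f)\in\{1,2,\dots,\infty\}.
\]
The loci $\{\mu\geq k\}$ and $\{\mu=k\}$ are defined by conditions on finite jets, so they have codimensions in $\mm^{\oplus n}$. We set
\[
	\gamma_n(k)=\codim\{\mu=k\},\qquad \mu_n(a)=\max\{k \mid \codim\{\mu\geq k\}\leq a\}.
\]
Thus $\mu_n(a)$ is the largest multiplicity of the general member of a family of codimension at most $a$.

\begin{thm}[Theorem~\ref{thm:lower} \& Proposition~\ref{prop:upper}] \label{thm:intro:mult}
For every $k\geq 2$,
\[
	1+\frac{k-n}{(n-1)!}\ \leq\ \codim\{\mu\geq k\}\ \leq\ \gamma_n(k)\ \leq\ \frac{k}{(n-1)!}+O(k^{1-1/n}).
\]
In particular, $\mu_n(a)\leq (n-1)!\,(a-1)+n$ for all $a\geq1$, and
\[
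	\lim_{a\to\infty}\frac{\mu_n(a)}{a}=(n-1)!.
\]
\end{thm}

For a smooth variety $X$, let $\Lci_d X$ be the open subset of the Hilbert scheme of $d$ points which parametrizes local complete intersections. When $X$ is not complete, one can add a point near infinity. We write $H_*(\Lci_d X,\Lci_{d-1}X)$ for the relative homology of this operation (see \S\ref{subsubsec:stabilization}).

\begin{thm}[Theorems~\ref{thm:stability} \& \ref{thm:optimal}] \label{thm:intro:stability}
Let $X$ be a smooth, connected, quasi-projective, non-complete complex variety of dimension $n\geq 2$. Then $H_i(\Lci_d X,\Lci_{d-1}X;\ZZ)$ vanishes
\begin{enumerate}[\quad (i)]
	\item for $i<d/2$, if $n\leq 3$;
	\item for $i\leq 2d/(n-1)!$, if $n\geq 4$.
\end{enumerate}
The slope in \textup{(ii)} is optimal for every $X$, even rationally: if $s>2/(n-1)!$, then for infinitely many $d$ there is an $i<sd$ with $H_i(\Lci_d X,\Lci_{d-1}X;\QQ)\neq 0$.
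\end{thm}

Let $\MU(n)$ be the Thom space of the universal complex vector bundle of rank $n$.

\begin{thm}[Theorem~\ref{thm:stable}] \label{thm:intro:stable}
Scanning induces an isomorphism
\[
	\varinjlim_d H_*(\Lci_d\CC^n;\ZZ)\simeq H_*(\Omega^{2n}_0\MU(n);\ZZ).
\]
\end{thm}

\begin{rmk}
The extreme monomials of resultants were described by Gelfand, Kapranov and Zelevinsky~\cite{GKZ} and by Sturmfels~\cite{Stu}. The relation between singularities of a hypersurface and codimensions of contact loci is due to Musta\c{t}\u{a}~\cite{Mus}. Our contribution to Theorem~\ref{thm:intro:mult} is the choice of a balanced monomial and its use for bounding multiplicities. Pukhlikov's method is different: it is an induction on the number of equations. For general results that deduce stability from information about collisions, see Kupers and Miller~\cite{KM}.
\end{rmk}

\begin{rmk}
We do not determine the exact values of $\mu_n(a)$ for $n\geq3$, and we do not claim that the slope $1/2$ is optimal for $n\leq3$. The stable homology is computed only for $X=\CC^n$.
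\end{rmk}

\subsection{Contents} In \S\ref{sec:resultant} we construct the monomial degeneration of the resultant, and in \S\ref{sec:mult} we use it to prove Theorem~\ref{thm:intro:mult}. These two sections are elementary and independent of the rest.

\S\ref{sec:stability} translates the result into a statement about Hilbert schemes and proves Theorem~\ref{thm:intro:stability}. \S\ref{sec:stable} computes the stable homology, using the general facts recalled in Appendix~\ref{sec:appendix}. \S\ref{sec:consequences} gives some corollaries and an example.

\subsection{Conventions and notation}
\subsubsection{Algebraic geometry} We work over $\CC$, and varieties carry the analytic topology. Dimensions are complex unless they are called real. The codimension of a reducible set is the least codimension of a component. Throughout, $n=m+1\geq2$, and implied constants depend only on $n$.

\subsubsection{Topology} Homology has integer coefficients unless others are indicated. We write $\Conf_j M$ for the space of $j$-element subsets of $M$. For a closed subset $F$ of an oriented manifold $M$ of real dimension $r$, Poincar\'e duality takes the form
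\[
	H_i(M,M\setminus F)\simeq H^{r-i}_c(F). \teq\label{eq:duality}
\]

\section{A balanced monomial of the resultant} \label{sec:resultant}
In this section we compute one initial form of the resultant on $(\PP^1)^m$. The answer can be extracted from~\cite{Stu}. We give a direct proof, which lifts solutions of binomial systems as in~\cite{HS}.

\subsection{The resultant} \label{subsec:resultant} Fix $e\geq2$, and let $A=\{0,\dots,e\}^m$. Consider $m+1$ polynomials
\[
	g_i=\sum_{a\in A}c_{i,a}x^a,\qquad i=0,\dots,m,
\]
in the variables $x_1,\dots,x_m$. Their resultant $R(c)$ is the Chow form of $(\PP^1)^m$ embedded by $\OO(e,\dots,e)$; see~\cite[Ch.~3 and 8]{GKZ}. We use only two of its properties:
\begin{enumerate}[\quad (i)]
	\item $R$ is a non-zero polynomial, homogeneous of degree $m!\,e^m$ in the coefficients of each $g_i$;
	\item $R$ vanishes whenever the $g_i$ have a common zero, over any extension field of $\CC$.
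\end{enumerate}

\subsection{Weights} \label{subsec:weights}
\subsubsection{} For each $j\in\{1,\dots,m\}$, choose a bijection $\sigma_j:\{0,\dots,m\}\to\{1,\dots,n\}$. Put
\[
	\lambda_{ij}(b)=n(b-1)+\sigma_j(i)\quad(1\leq b\leq e),\qquad w_i(a)=\sum_{j=1}^m\sum_{b=1}^{a_j}\lambda_{ij}(b).
\]
For fixed $j$, the numbers $\lambda_{ij}(b)$ are pairwise distinct. They are the positions of the walls of the $i$-th grid in the $j$-th direction. For a variable $\tau$ and a tuple $u=(u_{i,a})$, we write $\tau^wu$ for the tuple $(\tau^{w_i(a)}u_{i,a})$.

\subsubsection{} \label{subsubsec:epsilon} For $a\in A$, let $\varepsilon_i(a)$ be the number of bijections
\[
	\pi:\{1,\dots,m\}\to\{0,\dots,m\}\setminus\{i\}
\]
such that $\sigma_j(\pi(j))<\sigma_j(i)$ whenever $a_j=0$, and $\sigma_j(\pi(j))>\sigma_j(i)$ whenever $a_j=e$. Clearly $\varepsilon_i(a)\leq m!$. Let
\[
	M(u)=\prod_{i,a}u_{i,a}^{\varepsilon_i(a)}.
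\]

\begin{prop} \label{prop:initial}
There are an integer $r$ and a constant $\kappa\neq0$ such that $\tau^{-r}R(\tau^wu)$ is a polynomial in $\tau$ and $u$ whose value at $\tau=0$ is $\kappa M(u)$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:initial}} Write $R(\tau^wu)=\tau^r(R^{\mathrm{in}}(u)+O(\tau))$ with $R^{\mathrm{in}}\neq0$. We work over $\CC((\tau))$, with $c=\tau^wu$.

\subsubsection{Dominant terms} \label{subsubsec:dominant} Let $y\in\ZZ^m$, and substitute $x_j=\tau^{-y_j}z_j$. The term $u_{i,a}z^a$ of $g_i$ then carries $\tau$ to the power
\[
	\sum_{j=1}^m\sum_{b=1}^{a_j}\bigl(\lambda_{ij}(b)-y_j\bigr).
\]
This can be minimized separately for each $j$, and $\lambda_{ij}$ is increasing. If $y_j=\lambda_{ij}(b)$ for some $b$, the $j$-th summand is minimal exactly at $a_j=b-1$ and $a_j=b$. Otherwise it is minimal only at $a_j=\#\{b\mid\lambda_{ij}(b)<y_j\}$.

\subsubsection{The common zeros of $m$ equations} Fix $i$, and give non-zero complex values to all $u_{i',a}$ with $i'\neq i$. For a bijection $\pi:\{1,\dots,m\}\to\{0,\dots,m\}\setminus\{i\}$ and a vector $b\in\{1,\dots,e\}^m$, take
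\[
	y_j=\lambda_{\pi(j)j}(b_j).
\]
By \S\ref{subsubsec:dominant}, the polynomial $g_{\pi(j)}$ has exactly two dominant terms, and their exponents differ by one in the $j$-th coordinate. After dividing by a power of $\tau$, its reduction modulo $\tau$ is therefore a monomial times $\alpha_j+\beta_jz_j$, with $\alpha_j,\beta_j\in\CC^\times$.

The reduced system has a simple zero in $(\CC^\times)^m$. By Hensel's lemma it lifts to a common zero $p_{\pi,b}$ of the $g_{i'}$, $i'\neq i$, whose $j$-th coordinate has order $-y_j$ in $\tau$. The vector $y$ determines $(\pi,b)$, so we have found $m!\,e^m$ distinct common zeros.

\subsubsection{The remaining equation} As a polynomial in the variables $u_{i,a}$, the resultant has degree $m!\,e^m$ and vanishes on the $m!\,e^m$ distinct hyperplanes $g_i(p_{\pi,b})=0$. Hence it is a $\CC((\tau))$-multiple of $\prod_{\pi,b}g_i(p_{\pi,b})$.

By \S\ref{subsubsec:dominant} again, $g_i(p_{\pi,b})$ has a single dominant term. Its exponent $a=a(\pi,b)$ is given by
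\[
	a_j=\begin{cases} b_j-1 & \text{if }\sigma_j(\pi(j))<\sigma_j(i),\\ b_j & \text{if }\sigma_j(\pi(j))>\sigma_j(i).\end{cases}
\]
Given $a$ and $\pi$, there is at most one $b$ with $a=a(\pi,b)$. It exists precisely when $\pi$ satisfies the conditions of \S\ref{subsubsec:epsilon}. Consequently
\[
	\tau^{-r}R(\tau^wu)=C\cdot\Bigl(\prod_a u_{i,a}^{\varepsilon_i(a)}+O(\tau)\Bigr)
\]
for some $C\in\CC((\tau))$. The left hand side has no pole at $\tau=0$, so $C\in\CC[[\tau]]$.

Setting $\tau=0$, we see that $R^{\mathrm{in}}$ is a scalar multiple of $\prod_a u_{i,a}^{\varepsilon_i(a)}$ for all non-zero values of the other variables. Thus every monomial of $R^{\mathrm{in}}$ has exponent $\varepsilon_i(a)$ in $u_{i,a}$. Since $i$ was arbitrary, $R^{\mathrm{in}}=\kappa M$. \qed

\section{Multiplicities in generic families} \label{sec:mult}
We now prove Theorem~\ref{thm:intro:mult}. We first compare the multiplicity with the order of a resultant, then apply the degeneration of \S\ref{sec:resultant}, and finally construct families which attain the bound asymptotically. The variables will be called $x_1,\dots,x_m,t$, and the equations $f_0,\dots,f_m$.

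\subsection{Elimination}
\subsubsection{} \label{subsubsec:jets} We have $\mu(f)\geq k$ if and only if $\dim\OO/((f)+\mm^k)\geq k$. Indeed, if this dimension is less than $k$, then $(f)+\mm^j=(f)+\mm^{j+1}$ for some $j<k$, and Nakayama's lemma gives $\mm^j\subset(f)$. So $\{\mu\geq k\}$ is a Zariski closed condition on $f$ modulo $\mm^k$.

\subsubsection{} Fix $k\geq2$ and $e\geq k$. Let $V$ be the vector space of tuples
\[
	f_i=\sum_{a\in A}c_{i,a}(t)\,x^a,\qquad c_{i,a}\in\CC[t],\quad \deg c_{i,a}\leq e.
\]
Let $V_0=V\cap\mm^{\oplus n}$ and $Y=\{f\in V_0\mid\mu(f)\geq k\}$. Since $V_0$ surjects onto $(\mm/\mm^k)^{\oplus n}$, the codimension of $Y$ in $V_0$ is that of $\{\mu\geq k\}$. For $f\in V$, we write $R_f(t)=R(c(t))$ and $M_f(t)=M(c(t))$.

\begin{lem} \label{lem:order}
If $f\in Y$, then $t^k$ divides $R_f$.
\end{lem}
\begin{proof}
The zeros in $\CC^n$ of a general $g\in V$ are simple, by Sard's theorem applied to the constant terms. They also have distinct $t$-coordinates. Indeed, pairs of distinct points with the same $t$-coordinate form a family of dimension $2n-1$, and each pair imposes $2n$ independent conditions on $g$.

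Suppose that $\mu(f)<\infty$, and let $g$ tend to $f$ through such general tuples. Then $\mu(f)$ zeros of $g$ tend to the origin. Their $t$-coordinates are distinct roots of $R_g$ tending to $0$. Hence $t^{\mu(f)}$ divides $R_f$.

For arbitrary $f\in Y$, put $h=(t^k,x_1^k,\dots,x_m^k)$. The line $f+\CC h$ lies in $Y$ by \S\ref{subsubsec:jets}. Since $\mu(h)=k^n$ and $\{\mu>k^n\}$ is closed, $\mu(f+\theta h)=\mu(\theta^{-1}f+h)$ is finite for all but finitely many $\theta$. Divisibility by $t^k$ is a closed condition, so it holds at $\theta=0$ as well.
\end{proof}

\subsection{The lower bound} A good choice of the bijections $\sigma_j$ improves the constant term of the estimate. This will matter in \S\ref{sec:stability}, where many multiple points occur at once.

\subsubsection{} \label{subsubsec:corner} Choose the $\sigma_j$ so that
\[
	\sigma_j(j)=1,\qquad\sigma_j(0)=2,\qquad\text{and}\qquad\sigma_j(1)=3\ \text{ for }j\geq2.
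\]
Let $\delta_1,\dots,\delta_m\in A$ be the unit vectors. The definition of $\varepsilon$ gives the following values.
\begin{enumerate}[\quad (i)]
	\item $\varepsilon_i(a)=0$ if $i\geq1$ and $a_i=0$, because no value of $\sigma_i$ is less than $\sigma_i(i)$.
	\item $\varepsilon_0(0)=1$, because $\pi(j)=j$ is forced for all $j$.
	\item $\varepsilon_1(\delta_1)=m$. Here $\pi(j)\in\{j,0\}$ for $j\geq2$, and $\pi$ is determined by the free choice of $\pi^{-1}(0)$.
\end{enumerate}

\begin{thm} \label{thm:lower}
For $k\geq2$, we have $\codim\{\mu\geq k\}\geq 1+(k-n)/(n-1)!$.
\end{thm}
\begin{proof}
Let $V_1=\{f\in V_0\mid f_1\in\mm^2\}$, a subspace of codimension $n$ in $V_0$. It is the coordinate subspace of $V$ given by $\ord_tc_{i,a}\geq\nu^0_{i,a}$, where
\[
	\nu^0_{1,0}=2,\qquad \nu^0_{i,0}=1\ \ (i\neq1),\qquad\nu^0_{1,\delta_j}=1\ \ (1\leq j\leq m),
\]
and all other $\nu^0_{i,a}$ are zero. By \S\ref{subsubsec:corner},
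\[
	\sum_{i,a}\varepsilon_i(a)\,\nu^0_{i,a}=\varepsilon_0(0)+\varepsilon_1(\delta_1)=n. \teq\label{eq:corner}
\]

For $\tau\in\CC$, consider the cone
\[
	C_\tau=\{f\in V_1\mid \tau^{-r}R(\tau^wc(t))\equiv0\bmod t^k\}.
\]
By Proposition~\ref{prop:initial}, its equations are polynomial in $\tau$, and $C_0=\{f\in V_1\mid M_f\equiv 0\bmod t^k\}$. Rescaling the coordinates preserves $V_1$, so $C_\tau\simeq C_1$ for $\tau\neq0$. Moreover $Y\cap V_1\subset C_1$ by Lemma~\ref{lem:order}. Fiber dimension is upper semicontinuous in the projectivized family, and we get
\[
	\dim(Y\cap V_1)\leq\dim C_1\leq\dim C_0.
\]

Given $f\in C_0$, put $\nu_{i,a}=\min(\ord_tc_{i,a},\,e+1)$. Then $\nu\geq\nu^0$, and $\sum\varepsilon_i(a)\nu_{i,a}\geq k$ because $e\geq k$. The point $f$ lies in the coordinate subspace $\{\ord_tc_{i,a}\geq\nu_{i,a}\}$, whose codimension in $V_1$ is
\[
	\sum_{i,a}(\nu_{i,a}-\nu^0_{i,a})\ \geq\ \frac1{m!}\sum_{i,a}\varepsilon_i(a)(\nu_{i,a}-\nu^0_{i,a})\ \geq\ \frac{k-n}{m!}.
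\]
The first inequality uses $\varepsilon_i(a)\leq m!$, and the second uses~\eqref{eq:corner}. There are finitely many possible $\nu$, so $Y\cap V_1$ has codimension at least $n+(k-n)/m!$ in $V_0$.

Since $k\geq2$, the linear parts of the components of any $f\in Y$ are dependent. Therefore
\[
	\Bigl\{([\theta],f)\in\PP^{m}\times Y\ \Big|\ \sum_i\theta_if_i\in\mm^2\Bigr\}
\]
surjects onto $Y$. As $Y$ is invariant under $\mathrm{GL}_n$ acting on the equations, each fiber over $\PP^m$ is isomorphic to $Y\cap V_1$. Hence $\dim Y\leq\dim(Y\cap V_1)+n-1$, which gives the claim.
\end{proof}

\subsection{The upper bound}
\begin{prop} \label{prop:upper}
We have $\gamma_n(k)\leq k/(n-1)!+O(k^{1-1/n})$.
\end{prop}
\begin{proof}
Let $p=\lfloor k^{1/n}\rfloor$, and write $k=p^{m}p'+j$ with $0\leq j<p^{m}$. Then $p\leq p'\leq p+O(1)$.

General $f_1,\dots,f_m\in\mm^p$ define a reduced curve with $p^m$ smooth branches, whose tangents are distinct. Choose a branch $\Gamma$. The elements $f_0\in\mm^{p'}$ vanishing to order at least $p'+j$ on $\Gamma$ form a subspace of codimension $j$. A general member of it has order $p'+j$ on $\Gamma$ and order $p'$ on the other branches. This is clear for $j=0$. For $j>0$, one such member is $h\ell^{p'-1}+\ell^{p'+j}$, where $\ell$ is a general linear form and $h=0$ is a smooth hypersurface containing $\Gamma$ and transverse to the other branches.

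The multiplicity is the sum of the orders of $f_0$ on the branches, so $\mu(f)=k$. Counting conditions,
\[
	\gamma_n(k)\leq m\binom{p+m}{n}+\binom{p'+m}{n}+j=\frac{n\,p^n}{n!}+O(p^{n-1}).
\]
Since $p^n=k+O(k^{1-1/n})$, this is the asserted bound.
\end{proof}

\section{Homological stability} \label{sec:stability}
This section proves Theorem~\ref{thm:intro:stability}. We begin by relating $\gamma_n(k)$ to the punctual Hilbert scheme. We then stratify by the non-reduced part of a subscheme and apply the stability theorem for configuration spaces to the reduced part. This use of compactly supported cohomology follows Segal~\cite{Seg} and Kupers, Miller and Tran~\cite{KMT}.

\subsection{Subschemes and their equations}
\subsubsection{} Let $X$ be smooth of dimension $n$. A finite local complete intersection in $X$ is unobstructed, and its normal sheaf is free of rank $n$. Hence $\Lci_dX$ is smooth of dimension $nd$. For $U\subset X$ open, $\Lci_dU$ denotes the open set of subschemes supported in $U$. Let $P_k\subset\Lci_k\CC^n$ be the closed subvariety of subschemes supported at the origin.

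\subsubsection{} Let $e\geq k\geq1$, and let $G_e$ be the Grassmannian of $n$-dimensional spaces $E$ of polynomials on $\CC^n$ of degree at most $e$. We write $G_e^{\leq k}$ and $G_e^{=k}$ for the loci where $\dim\OO/E\OO$ is at most $k$ and equal to $k$. Define
\[
	\widetilde G=\{(E,Z)\in G_e\times\Lci_k\CC^n\mid E\subset I_Z \text{ generates $I_Z$ at each point of }\Supp Z\cup\{0\}\},
\]
with projections $q:\widetilde G\to G_e^{\leq k}$ and $z:\widetilde G\to\Lci_k\CC^n$.

\begin{lem} \label{lem:equations}
The map $q$ is a local biholomorphism, and it restricts to a bijection from $z^{-1}(P_k)=q^{-1}(G_e^{=k})$ onto $G_e^{=k}$. The map $z$ is a submersion whose fibers over $P_k$ are non-empty affine spaces. In particular,
\[
	\dim P_k=nk-n-\gamma_n(k).
\]
\end{lem}
\begin{proof}
If $(E,Z)\in\widetilde G$, then the zeros near $Z$ of the spaces close to $E$ form a finite flat family of length $k$. This family is a local inverse to $q$. The ring $\OO/E\OO$ is the local ring of $Z$ at the origin. It has length $k$ exactly when $Z\in P_k$, and in that case $E$ determines $Z$.

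Polynomials of degree at most $e$ surject onto $\OO_Z$, so their subspaces $I_{Z,\leq e}$ form a vector bundle over $\Lci_k\CC^n$. The space $\widetilde G$ is open in the associated Grassmann bundle, so $z$ is a submersion. For $Z\in P_k$ we have $\mm^{k+1}\subset\mm I_Z$, and hence $I_{Z,\leq e}\to I_Z/\mm I_Z$ is surjective. The fiber of $z$ is the affine space of splittings of this map.

It follows that $P_k$ and $G_e^{=k}$ have the same codimension in their ambient spaces. Passing from $E$ to a basis of $E$, we see that this codimension is $n+\gamma_n(k)$.
\end{proof}

\subsection{The stratification} From now on, $X$ is as in Theorem~\ref{thm:intro:stability}.

\subsubsection{} \label{subsubsec:strata} Let $\lambda=(k_1,\dots,k_l)$ be a possibly empty partition with all parts at least $2$, and suppose that $j=d-|\lambda|\geq0$. Let $S_\lambda\subset\Lci_dX$ consist of the subschemes whose non-reduced components have lengths $k_1,\dots,k_l$. These sets stratify $\Lci_dX$. Put
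\[
	P_\lambda=\prod_iP_{k_i},\qquad \gamma(\lambda)=\sum_i\gamma_n(k_i).
\]

Recording the supports of the non-reduced components gives a map $S_\lambda\to C_\lambda X$ to a configuration space of $l$ points labeled by the parts of $\lambda$. This is a fiber bundle, whose fiber over $\mathbf{x}$ is
\[
	P_\lambda\times\Conf_j(X\setminus\mathbf{x}).
\]
To trivialize it locally, translate the non-reduced components in holomorphic charts and move the reduced points by an isotopy. By Lemma~\ref{lem:equations}, $S_\lambda$ has codimension $\gamma(\lambda)$.

\subsubsection{Stabilization} \label{subsubsec:stabilization} The manifold $X$ is the interior of a compact manifold with non-empty boundary. Let $X'\subset X$ be the complement of a closed collar, and let $D$ be an open ball in the collar. The inclusion $C_\lambda X'\subset C_\lambda X$ is a homotopy equivalence. By Poincar\'e duality, it induces an isomorphism on $H^*_c$ with coefficients in any local system. The Leray spectral sequence then gives
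\[
	H^*_c(S_\lambda|_{C_\lambda X'})\simeq H^*_c(S_\lambda). \teq\label{eq:shrink}
\]

The same argument applies if we record the supports of all components, including the reduced ones. It shows that $\Lci_dX'\subset\Lci_dX$ induces an isomorphism on $H^*_c$, and hence on homology. The stabilization map is the open embedding
\[
	\Lci_{d-1}X'\times D\hookrightarrow\Lci_dX,\qquad (Z,x)\mapsto Z\sqcup\{x\}.
\]
Let $F$ be the complement of its image. By~\eqref{eq:duality}, the relative homology of the stabilization map is
\[
	H_i(\Lci_dX,\Lci_{d-1}X)=H_c^{2nd-i}(F). \teq\label{eq:relative}
\]

\subsubsection{} \label{subsubsec:segal} We use the following theorem of McDuff and Segal (\cite{McD},~\cite[Appendix]{Seg}; see also~\cite[Thm.~A]{RW}). Let $M$ be the interior of a connected manifold with non-empty boundary, of real dimension at least $2$. Then adding a point near the boundary induces an isomorphism $H_i(\Conf_{j-1}M)\to H_i(\Conf_jM)$ for $i\leq(j-1)/2$. In particular, the relative homology vanishes for $i<j/2$.

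\begin{lem} \label{lem:stratum}
We have $H^{2nd-i}_c(F\cap S_\lambda)=0$ for $i<2\gamma(\lambda)+j/2$.
\end{lem}
\begin{proof}
Over $C_\lambda X\setminus C_\lambda X'$, the set $F\cap S_\lambda$ is all of $S_\lambda$. This closed part has no compactly supported cohomology, by~\eqref{eq:shrink}.

The fiber of $F\cap S_\lambda$ over $\mathbf{x}\in C_\lambda X'$ is $P_\lambda\times F_{\mathbf{x}}$, where $F_{\mathbf{x}}$ is the complement of $\Conf_{j-1}(X'\setminus\mathbf{x})\times D$ in $\Conf_j(X\setminus\mathbf{x})$. By \S\ref{subsubsec:segal} and~\eqref{eq:duality}, $H^*_c(F_{\mathbf{x}})$ vanishes above degree $2nj-j/2$. This is also true for $j=0$, when $F_{\mathbf{x}}$ is a point.

The base has real dimension $2nl$. The K\"unneth formula and the Leray spectral sequence therefore give vanishing above degree
\[
	2nl+2\dim P_\lambda+2nj-j/2=2nd-2\gamma(\lambda)-j/2,
\]
where the equality comes from Lemma~\ref{lem:equations}.
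\end{proof}

\subsection{The stable range} Theorem~\ref{thm:lower} implies that, for all $k\geq2$,
\[
	2\gamma_n(k)\geq\frac k2\ \ \text{ if }n\leq3,\qquad\qquad 2\gamma_n(k)>\frac{2k}{(n-1)!}\ \ \text{ if }n\geq4. \teq\label{eq:slopes}
\]
The second inequality is strict because $(n-1)!>n$ for $n\geq4$.

\begin{thm} \label{thm:stability}
For $d\geq1$, the group $H_i(\Lci_dX,\Lci_{d-1}X)$ vanishes for $i<d/2$ if $n\leq3$, and for $i\leq2d/(n-1)!$ if $n\geq4$.
\end{thm}
\begin{proof}
By~\eqref{eq:slopes}, the number $2\gamma(\lambda)+j/2$ is at least $d/2$ if $n\leq3$. If $n\geq4$, it is strictly greater than $2d/(n-1)!$, since $1/2>2/(n-1)!$. Now apply Lemma~\ref{lem:stratum} to each stratum of $F$, and use~\eqref{eq:relative}.
\end{proof}

\subsection{Optimality} The first multiplicity that is unusually cheap produces an unstable class.

\begin{lem} \label{lem:first}
Let $0<s\leq1/2$, and suppose that $k\geq2$ is the least integer with $2\gamma_n(k)<sk$. Then $H_{2\gamma_n(k)}(\Lci_kX,\Lci_{k-1}X;\QQ)\neq0$.
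\end{lem}
\begin{proof}
Take $d=k$ and put $r=2nk-2\gamma_n(k)$. The stratum $S_{(k)}$ is closed and contained in $F$. It is a complex variety of dimension $r/2$, so $H^r_c(S_{(k)};\QQ)\neq0$.

For any other $\lambda$, all parts are less than $k$. The minimality of $k$ gives
\[
	2\gamma(\lambda)+j/2\geq sk>2\gamma_n(k).
\]
By Lemma~\ref{lem:stratum}, $H^*_c(F\setminus S_{(k)})$ vanishes in degrees $\geq r$. Thus $H^r_c(F)\simeq H^r_c(S_{(k)})$, and we conclude by~\eqref{eq:relative}.
\end{proof}

\begin{thm} \label{thm:optimal}
Let $n\geq4$ and $s>2/(n-1)!$. For infinitely many $d$, the groups $H_i(\Lci_dX,\Lci_{d-1}X;\QQ)$ with $i<sd$ do not all vanish.
\end{thm}
\begin{proof}
Let $2/(n-1)!<s'\leq\min(s,1/2)$. By Proposition~\ref{prop:upper}, there is a least $k=k(s')\geq2$ with $2\gamma_n(k)<s'k$. Lemma~\ref{lem:first} gives a non-zero group for $d=k$, in a degree less than $sk$. Since the inequality in~\eqref{eq:slopes} is strict for each $k$, we have $k(s')\to\infty$ as $s'$ decreases to $2/(n-1)!$.
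\end{proof}

\section{The stable homology} \label{sec:stable}
We now take $X=\CC^n$ and identify the limit. We use the scanning method of Segal and McDuff~\cite{Seg, McD}, phrased with sheaves on manifolds as in~\cite{MW}. Diffeomorphisms do not act on subschemes, so we arrange the argument to use only translations and dilations. We first deloop one real coordinate at a time, and then identify the last delooping with $\MU(n)$.

Throughout the section, $|\mathcal{F}|$ denotes the space associated with a sheaf $\mathcal{F}$ on smooth manifolds (see \S\ref{subsec:sheaves}).

\subsection{Germs of subschemes}
\subsubsection{} Let $K\subset\CC^n$ be locally closed, and choose an open set $U$ in which $K$ is closed. For a manifold $S$, consider smooth maps $S\to\bigsqcup_{d\geq0}\Lci_dU$. Identify two such families if they agree on a neighborhood of $S\times K$ in $S\times U$. Let $\LL(K)$ be the associated sheaf of sets, pointed by the empty subscheme.

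Near a point $s_0\in S$, a family splits uniquely into a part supported on $K$ at $s_0$ and a part which stays away from $K$. The stalk of $\LL(K)$ at $s_0$ is therefore the set of germs of families $Z$ with
\[
	\Supp Z_{s_0}\subset K.
\]
In particular, $\LL(K)$ is independent of $U$. It admits restriction maps to closed subsets of $K$ and extension maps from open subsets. It takes finite topological disjoint unions to products. If $K$ is open, it is represented by $\bigsqcup_d\Lci_dK$.

\subsubsection{} Write $\CC^n=\RR^{2n}$. For $0\leq j<2n$ and a locally closed $I\subset\RR$, put
\[
	\LL_j[I]=\LL(\{0\}^j\times I\times\RR^{2n-j-1}).
\]
We abbreviate $\LL_j=\LL_j[\RR]$, and put $\LL_{2n}=\LL(\{0\})$. Thus $\LL_{j+1}=\LL_j[\{0\}]$. We call the $(j+1)$-st coordinate of a point its \emph{height}. Translating in this coordinate and then restricting to height zero defines the scanning map
\[
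	|\LL_j|\to\Omega|\LL_{j+1}|.
\]

\begin{lem} \label{lem:moves}
\begin{enumerate}[\quad (i)]
	\item An inclusion $I\subset I'$ of non-empty open intervals induces an equivalence $|\LL_j[I]|\simeq|\LL_j[I']|$.
	\item If $j\geq1$, then $|\LL_j[I]|$ is connected for every open $I$.
	\item For $b>0$, the space $|\LL_j[[0,b)]|$ is contractible.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), suppose first that $I'$ is bounded. Dilations of $\CC^n$ toward a point of $\{0\}^j\times I\times\RR^{2n-j-1}$ act on both sheaves, and a small enough one carries the second into the first. This gives a homotopy inverse. The general case follows by taking filtered unions. For (ii), translate a representative in the first coordinate until its germ is empty. For (iii), translate downward in height by an amount increasing from $0$ to $b$.
\end{proof}

\subsection{Delooping}
\subsubsection{} Let $\mathcal{T}$ be the set of finite subsets $T\subset(-1,1)\setminus\{0\}$ containing elements of both signs. We regard it as a category with a morphism $T\to T'$ whenever $T\supset T'$. Put $I_T=(\min T,\max T)\setminus T$.

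Let $J$ be either $\{0\}$ or $[0,b)$ with $b\geq1$, and put $K_T=(I_T\cup J)\setminus T$. Restriction to the intersection followed by extension gives compatible maps
\[
	\LL_j[K_T]\to\LL_j[K_{T'}]\qquad\text{and}\qquad\LL_j[K_T]\to\LL_j[J].
\]

\begin{lem} \label{lem:resolution}
The map $\hocolim_{T\in\mathcal{T}}\LL_j[K_T]\to\LL_j[J]$ is an equivalence.
\end{lem}
\begin{proof}
We check this on stalks. The homotopy fiber over a germ $Z$ is the nerve of a non-empty poset of pairs $(T,W)$. Here $T$ avoids the heights of the points of $Z_{s_0}$, and $W$ is a germ whose points at $s_0$ have heights in $K_T\setminus J$.

Consider finitely many such pairs. Choose $\eta>0$ smaller than the absolute values of all elements of the sets $T$, and of all non-zero heights occurring in $Z$ and in the germs $W$. Then
\[
	(T,W)\longleftarrow(T\cup\{\pm\eta\},W)\longrightarrow(\{\pm\eta\},\emptyset)
\]
is natural in $(T,W)$. Thus the inclusion of every finite subposet is null-homotopic, and the nerve is contractible.
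\end{proof}

Let $\Lci_\infty\CC^n$ be the mapping telescope of the stabilization maps.

\begin{prop} \label{prop:deloop}
For $1\leq j<2n$, scanning gives an equivalence $|\LL_j|\simeq\Omega|\LL_{j+1}|$. For $j=0$, it gives a homology isomorphism $\ZZ\times\Lci_\infty\CC^n\to\Omega|\LL_1|$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:resolution}, the restriction map $|\LL_j[[0,b)]|\to|\LL_{j+1}|$ is the homotopy colimit over $\mathcal{T}$ of the projections
\[
	|\LL_j[I_T]|\times|\LL_j[(\max T,b)]|\to|\LL_j[I_T]|.
\]
A morphism $T\to T'$ acts on the fibers by adjoining a fixed subscheme with heights between $\max T'$ and $\max T$.

Let $j\geq1$. By Lemma~\ref{lem:moves}(i) and (ii), these maps of fibers are equivalences. By \S\ref{subsec:fibration}, the space $|\LL_j[(\max T,b)]|\simeq|\LL_j|$ is then the homotopy fiber of the restriction map. The total space is contractible by Lemma~\ref{lem:moves}(iii). Since the contraction is by translation, the resulting equivalence from the fiber to $\Omega|\LL_{j+1}|$ is the scanning map.

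Let $j=0$. We pass to the telescope over $b=1,2,\dots$, along the maps which adjoin a reduced point at height $b+\frac12$. The total space is still contractible, and the fibers become $\ZZ\times\Lci_\infty\CC^n$. The space of local complete intersections of length $k$ in a slab is connected, since it is smooth and the reduced subschemes are dense. So adjoining a fixed subscheme of length $k$ from below is homotopic to adjoining $k$ reduced points. After a dilation into a small ball, these points can be moved around that ball to lie above it. At each finite stage the map is therefore homotopic to $k$-fold stabilization, and it induces an isomorphism on the homology of the telescope. The homology version of \S\ref{subsec:fibration} finishes the proof.
\end{proof}

\subsection{Germs at a point} We compare $|\LL_{2n}|$ with $\MU(n)$ one multiplicity at a time. Filtrations of cobordism classifying spaces by singularity type appear in the work of Kazarian~\cite{Kaz}.

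\begin{prop} \label{prop:MU}
There is an equivalence $\MU(n)\simeq|\LL_{2n}|$.
\end{prop}
\begin{proof}
Let $\LL^{\leq k}\subset\LL_{2n}$ be the subsheaf of families whose members have length at most $k$ at the origin. These subsheaves exhaust $\LL_{2n}$, and $\LL^{\leq0}$ is a point. For $1\leq k\leq e$, taking germs of zero schemes gives a commutative square of pairs
\[
\xymatrix{
	(\widetilde G,\ \widetilde G\setminus z^{-1}P_k)\ar[r]^-{q}\ar[d]_z & (G_e^{\leq k},\ G_e^{\leq k-1})\ar[d]\\
	(\Lci_k\CC^n,\ \Lci_k\CC^n\setminus P_k)\ar[r] & (\LL^{\leq k},\ \LL^{\leq k-1}).
}
\]
Both horizontal maps induce isomorphisms on relative homology by \S\ref{subsubsec:excision}. Its hypothesis holds for the top map by Lemma~\ref{lem:equations}, and for the bottom map by the description of the stalks. Under~\eqref{eq:duality}, the left map becomes integration along the fibers of $z^{-1}P_k\to P_k$. This is an isomorphism, because the fibers are affine spaces. Hence the right map is an isomorphism on relative homology too. By induction on $k$,
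\[
	H_*(G_e^{\leq e},G_e^{\leq0})\simeq\widetilde H_*(|\LL^{\leq e}|).
\]

By Theorem~\ref{thm:lower}, the codimension of $G_e\setminus G_e^{\leq e}$ tends to infinity with $e$. So the colimit of the $G_e^{\leq e}$ is equivalent to the Grassmannian $G_\infty$ of $n$-dimensional spaces of polynomials. The complement of $G_\infty^{\leq0}$ is the Grassmannian of spaces of polynomials vanishing at the origin. It is a model for $B\mathrm{U}(n)$, and its normal bundle is the dual of the tautological bundle. Thus the homotopy cofiber of $G_\infty^{\leq0}\to G_\infty$ is $\MU(n)$.

We obtain a homology isomorphism $\MU(n)\to|\LL_{2n}|$. The source is simply connected. So is the target, by Proposition~\ref{prop:deloop} and Lemma~\ref{lem:moves}(ii). The map is therefore an equivalence.
\end{proof}

Propositions~\ref{prop:deloop} and~\ref{prop:MU}, together with Theorem~\ref{thm:stability}, give the following.

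\begin{thm} \label{thm:stable}
Scanning gives a homology isomorphism $\ZZ\times\Lci_\infty\CC^n\to\Omega^{2n}\MU(n)$. The induced map from $\Lci_d\CC^n$ to the corresponding component is an isomorphism on $H_i$ for $i+1<(d+1)/2$ if $n\leq3$, and for $i+1\leq2(d+1)/(n-1)!$ if $n\geq4$.
\end{thm}

\section{Consequences} \label{sec:consequences}
We record what the results above say about three classical invariants, and end with a numerical example.

\subsection{The punctual Hilbert scheme} Lemma~\ref{lem:equations} and Theorem~\ref{thm:intro:mult} determine the asymptotic dimension of the complete intersection locus.

\begin{cor}
The variety of complete intersection ideals of colength $k$ in $\CC[[x_1,\dots,x_n]]$ has dimension
\[
	\Bigl(n-\frac1{(n-1)!}\Bigr)k+O(k^{1-1/n}).
\]
\end{cor}

For comparison, the curvilinear ideals form a family of dimension $(n-1)(k-1)$.

\subsection{Log canonical thresholds of resultants}
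\begin{cor}
The log canonical threshold at the origin of the resultant $R$ of \S\ref{subsec:resultant} satisfies
\[
	\frac1{m!}\leq\lct(R)\leq\frac{(1+1/e)^m}{m!}.
\]
\end{cor}
\begin{proof}
The threshold is lower semicontinuous in families~\cite{DK}, so Proposition~\ref{prop:initial} gives $\lct(R)\geq\lct(M)\geq1/m!$. The threshold of a homogeneous polynomial is at most the number of variables divided by the degree. Here these are $n(e+1)^m$ and $n\cdot m!\,e^m$.
\end{proof}

\subsection{Odd Betti numbers}
\begin{cor}
For $d$ large, the least odd degree in which $\Lci_d\CC^n$ has non-zero rational cohomology is $2n+3$.
\end{cor}
\begin{proof}
We have $H^*(\MU(n);\QQ)=\QQ\oplus c_n\QQ[c_1,\dots,c_n]$. This ring is minimally generated by the products of $c_n$ with monomials in $c_1,\dots,c_{n-1}$. The only products of generators below degree $4n+4$ are $c_n\cdot c_n$ and $c_n\cdot(c_nc_1)$, and they are non-zero. In degree $4n+4$ there is the relation $(c_nc_1)^2=c_n\cdot(c_nc_1^2)$. Hence the first odd generator of the minimal model has degree $4n+3$.

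The rational cohomology of $\Omega_0^{2n}\MU(n)$ is free graded commutative on the dual of its rational homotopy. Its first odd class thus has degree $2n+3$, and Theorem~\ref{thm:stable} applies.
\end{proof}

\subsection{The case of fourfolds} For $n=4$, Theorem~\ref{thm:intro:mult} reads $\mu_4(a)\leq6a-2$, and the optimal slope is $1/3$. In particular, the range $i<d/2$ known for configuration spaces must fail, and we can bound where this first happens.

Four general equations of order $14$ have multiplicity $14^4=38416$, so
\[
	2\gamma_4(38416)\leq8\left(\binom{17}{4}-1\right)=19032<19208=\frac{38416}{2}.
\]
Apply Lemma~\ref{lem:first} with $s=1/2$. For every fourfold $X$ as in Theorem~\ref{thm:intro:stability}, there are $d\leq38416$ and $i<d/2$ such that $H_i(\Lci_dX,\Lci_{d-1}X;\QQ)\neq0$.

\appendix
\section{Homotopical remarks} \label{sec:appendix}
The following standard facts were used in \S\ref{sec:stable}.

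\subsection{Sheaves on manifolds} \label{subsec:sheaves}
\subsubsection{} For a sheaf of spaces $\mathcal{F}$ on the site of smooth manifolds, let $|\mathcal{F}|$ be the realization of the simplicial space obtained by evaluating $\mathcal{F}$ on the affine simplices $\{x_0+\dots+x_p=1\}\subset\RR^{p+1}$. This functor preserves homotopy colimits and finite products, and it sends a manifold to its homotopy type. In particular, it sends smooth homotopies to homotopies. A map of sheaves is an equivalence if it is so on stalks at all points of all manifolds. See~\cite{Dug, ADH}.

\subsubsection{Excision} \label{subsubsec:excision} Let $(\mathcal{F},\mathcal{F}')\to(\mathcal{G},\mathcal{G}')$ be a map of pairs, each consisting of a sheaf of sets and a subsheaf. Suppose that on every stalk it maps the complement of $\mathcal{F}'$ bijectively onto the complement of $\mathcal{G}'$. The associated square is then a homotopy pushout on stalks, and hence a homotopy pushout of sheaves. It follows that
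\[
	H_*(|\mathcal{F}|,|\mathcal{F}'|)\simeq H_*(|\mathcal{G}|,|\mathcal{G}'|).
\]

\subsection{Fibers of homotopy colimits} \label{subsec:fibration} Let $E\to B$ be a map of diagrams of spaces indexed by a small category. Suppose that each morphism $T\to T'$ induces an equivalence from every homotopy fiber of $E(T)\to B(T)$ to the corresponding homotopy fiber of $E(T')\to B(T')$. Then each of these fibers maps by an equivalence to the corresponding homotopy fiber of
\[
	\hocolim E\to\hocolim B.
\]
The same statement holds with ``integral homology isomorphism'' in place of ``equivalence'' in both the hypothesis and the conclusion. See~\cite{MS, ERW}.

\end{document}
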